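# The Picard variety of a smooth proper rigid space is semi-abeloid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartl and Lütkebohmert described the Picard variety of a smooth proper rigid space that has a strictly semistable model over a discrete valuation ring. We prove that their description holds for every smooth proper rigid space over every non-archimedean field, as Hansen–Li and Heuer expected. Following an idea of Pépin, we replace the semistable model by a model to which the relevant families of line bundles extend.

## 1. Introduction

Let $K$ be a field complete for a non-trivial non-archimedean absolute value, and let $\mathbb C_K$ be its completed algebraic closure. Let $X$ be a smooth, proper, geometrically connected rigid $K$-space. The Picard functor $\operatorname{Pic}_X$ is the étale sheafification of $T\mapsto\operatorname{Pic}(X\times T)$ on smooth rigid spaces. An *abeloid variety* is a smooth proper connected rigid group. A *semi-abeloid variety* is an extension of an abeloid variety by a torus.

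### Previous results

* Hartl and Lütkebohmert [HL] assume that $K$ is discretely valued and that $X$ has a strictly semistable formal model. They prove that $\operatorname{Pic}_X$ is representable, that $\operatorname{Pic}^0_X$ is semi-abeloid after a finite extension, and that the Néron–Severi group is finitely generated. The potential existence of such models is open in positive residue characteristic.
* Algebraic $X$ is covered by GAGA, and abeloid $X$ by [BL1].
* Warner [Wa] announced representability without a semistable model, but gave no description of $\operatorname{Pic}^0_X$. Granting representability, Li [Li] proved that $\operatorname{Pic}^0_X$ is proper if $X$ has projective reduction.
* In the $p$-adic case, Heuer described the topologically $p$-torsion part of $\operatorname{Pic}_X$ (see the introduction of [He]).

The general structure theorem is stated as an expectation in the introductions of [HaLi] and [He]. We prove it with no hypothesis on the reduction, the characteristic or the value group.

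### New results

**Theorem A.**

1. $\operatorname{Pic}_X$ is represented by a smooth separated rigid group.
2. After a finite separable extension of $K$, we have $\operatorname{Pic}^0_X\cong E/M$. Here $E$ is an extension
$$0\to\mathbb G_m^r\to E\to\mathfrak A_\eta\to0,$$
$\mathfrak A$ is a formal abelian scheme, and $M\subset E$ is a lattice of rank $\rho\le r$. In particular, $\operatorname{Pic}^0_X$ becomes an extension of an abeloid variety by $\mathbb G_m^{r-\rho}$.
3. The Néron–Severi group $\operatorname{Pic}(X_{\mathbb C_K})/\operatorname{Pic}^0_X(\mathbb C_K)$ is finitely generated.

Parts 2 and 3 are the main new assertions. The proof of part 1 does not use [Wa].

**Corollary B.** Put $g=\dim\mathfrak A_\eta$.

1. For every prime $\ell\ne\operatorname{char}K$, possibly equal to the residue characteristic, $\dim H^1_{\text{ét}}(X_{\mathbb C_K},\mathbb Q_\ell)=2g+r+\rho$.
2. If $K$ is a valued extension of $\mathbb Q_p$, then $h^{0,1}(X)=g+r$ and $h^{1,0}(X)=g+\rho$. Hence $h^{1,0}\le h^{0,1}$, with equality if and only if $\operatorname{Pic}^0_X$ is proper.

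Part 2 is the main theorem of [HaLi] without its semistability and discreteness assumptions.

### Method

Pépin [Pé] constructs Néron models of algebraic Picard varieties without resolution of singularities. He puts all the relevant line bundles in one family over a smooth parameter scheme. He extends that family by blowing up only the model of $X$. He then smoothens the Picard functor of the resulting "semi-factorial" model.

His parameter scheme comes from a Picard variety already known to be abelian. Here the Picard variety is the unknown, so we build the parameter space differently. Étale-local semistable charts and a norm argument give one model to which the $N$-th powers of all relevant families extend (§§3–4). Extracting $N$-th roots from its Picard scheme gives a smooth formal group, to which Pépin's procedure applies (§§5–6). The passage from the formal part to $E/M$ (§7) follows the plan of [HL].

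## 2. Conventions and quoted results

**Until §8, $K$ is algebraically closed.** Let $R$ be its valuation ring and $k$ its residue field. Put $\Gamma=|K^\times|$ and choose $\pi$ with $0<|\pi|<1$.

Gothic letters denote formal $R$-schemes topologically of finite type. The generic fibre of $\mathfrak U$ is $U$ or $\mathfrak U_\eta$, and its special fibre is $\mathfrak U_k$. The reduction of a point $u\in U(K)$ is $\bar u$. If $\mathfrak U$ is flat, every closed point of $\mathfrak U_k$ is such a reduction. Formal models of $X$ are proper.

Fix $x_0\in X(K)$. For any rigid space $T$, let $P(T)$ be the group of classes of line bundles on $X\times T$ rigidified along $x_0\times T$. Thus $P(T)=\operatorname{Pic}(X\times T)/\operatorname{Pic}(T)$. The functor $P$ is an étale sheaf, and it restricts to $\operatorname{Pic}_X$ on smooth spaces. We write it additively.

**(Q1) Normalization** ([BGR, §6.4], [BLR]). Call a flat formal scheme *distinguished* if its special fibre is reduced. Its structure sheaf then consists of all functions of supremum norm at most $1$. Products of distinguished formal schemes are distinguished. If $Z\to U$ is finite and $Z$ is reduced, the power-bounded functions on $Z$ define a distinguished model $\mathfrak Z$, finite over $\mathfrak U$. We call it the *normalization of $\mathfrak U$ in $Z$*.

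We use two consequences.

* Let $\mathfrak V\to\mathfrak U$ be affine and $\mathfrak T$ distinguished. A lift $T\to V$ of the generic fibre of a morphism $\mathfrak T\to\mathfrak U$ extends uniquely to $\mathfrak T\to\mathfrak V$.
* If $\mathfrak U$ is a group and $Z\to U$ is a finite homomorphism with $Z$ reduced, then $\mathfrak Z$ is a formal group. It is smooth because its special fibre is reduced.

**(Q2) Flattening** [BL2, Theorem 4.1]. Let $\mathfrak V\to\mathfrak U$ be a morphism of quasi-compact admissible formal schemes. A coherent sheaf on $\mathfrak V$ whose generic fibre is $U$-flat has flat strict transform after an admissible blow-up of $\mathfrak U$.

**(Q3) Local uniformization** ([Te, Theorem 3.4.1], extending a theorem of Hartl). A quasi-compact separated smooth rigid space has an étale covering by finitely many generic fibres of strictly semistable affine formal schemes.

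**(Q4) Seesaw.** For $L\in P(T)$, the condition $L=0$ is represented by a closed analytic subspace of $T$. This holds over any ground field and commutes with field extension. The proof in [Mu, §10] applies, using Kiehl's finiteness theorem.

**(Q5) Local constancy.** Let $T$ be smooth, $f:X\times T\to T$ the projection, and $\ell\ne\operatorname{char}K$ a prime. Then $R^if_*\mu_\ell$ is finite locally constant, with stalk $H^i(X,\mu_\ell)$ at each $K$-point. See [Hu, 2.6.1 and §6.2]. For $\ell=\operatorname{char}k$, see [SW, Theorem 10.5.1] or [LRZ].

**(Q6) Log regular rings.** Let $B$ be a local log regular ring, and let $U\subset\operatorname{Spec}B$ be the locus where the log structure is trivial. Every unit on $U$ is a unit of $B$ times a Laurent monomial [Ka, Theorem 11.6]. The class group of $B$ is that of its monoid [Is, Main Theorem B]. It is therefore generated by boundary divisors, so $\operatorname{Pic}(U)=0$.

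**Metrics.** A *metric* on a line bundle is a choice of norm on each fibre over a $K$-point. Let $\mathfrak U$ be distinguished. A metric on a line bundle $L$ on $U$ is *formal on $\mathfrak U$* if, locally on $\mathfrak U$, the bundle has a generator of norm $1$ everywhere. By (Q1), formal metrics on $L$ correspond to extensions of $L$ to a line bundle on $\mathfrak U$.

## 3. Line bundles on semistable charts

Call a quasi-compact separated formal scheme $\mathfrak Y$ *small* if it is given with a smooth morphism to
$$\operatorname{Spf}R\langle y_0,\dots,y_m\rangle/(y_0\cdots y_m-a),\qquad 0<|a|<1,$$
such that $D_I=\{y_i=0:i\in I\}\subset\mathfrak Y_k$ is non-empty and irreducible for every non-empty $I\subset\{0,\dots,m\}$. For $m=0$ this says that $\mathfrak Y$ is smooth and connected.

A strictly semistable formal scheme is covered by affine small ones. Indeed, near a closed point, absorb the invertible coordinates into another one and remove the components of the $D_I$ that miss the point.

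**Lemma 3.1.** Let $\mathfrak Y$ and $\mathfrak T$ be small, with equations $y_0\cdots y_m=a$ and $u_0\cdots u_s=b$. Every line bundle on $Y\times T$ has a metric that is formal on $\mathfrak Y\times\mathfrak T$. The ratio of two such metrics is
$$\gamma\,|y_1^{\alpha_1}\cdots y_m^{\alpha_m}u_1^{\beta_1}\cdots u_s^{\beta_s}|$$
for unique $\gamma\in\Gamma$, $\alpha\in\mathbb Z^m$ and $\beta\in\mathbb Z^s$.

*Proof.* Put $\mathfrak W=\mathfrak Y\times\mathfrak T$ and take $\pi=ab$. Consider the Zariski sheaves $\mathcal M=\mathcal O_{\mathfrak W}[1/\pi]^\times$ and $\overline{\mathcal M}=\mathcal M/\mathcal O_{\mathfrak W}^\times$.

*Step 1. Line bundles on $W$ are trivial locally on $\mathfrak W$, and $\overline{\mathcal M}$ is generated by $K^\times$, the $y_i$ and the $u_j$.*

Near a point $w$, write $\mathfrak W=\operatorname{Spf}\hat A$ with $A$ smooth over $R[y,u]/(\prod y_i-a,\prod u_j-b)$. Let $A^h$ be the henselization of $A$ along $\pi$. Then $\operatorname{Pic}(A^h[1/\pi])=\operatorname{Pic}(\hat A[1/\pi])$ by [GR, Corollary 5.4.42]. By density, every unit of $\hat A[1/\pi]$ is a unit of $A^h[1/\pi]$ times an element of $1+\pi\hat A$. After replacing $A$ by an étale neighbourhood, it therefore suffices to treat a line bundle or a unit over $A_w[1/\pi]$.

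These data descend to a subring $R_0\subset R$ containing $a$ and $b$. We take $R_0$ finitely generated over the prime field, or over $\mathbb Z_p$ in mixed characteristic. By [dJ, Theorems 4.1 and 6.5], $\operatorname{Spec}R_0$ has a regular alteration on which $V(\pi)$ is supported on a strict normal crossings divisor. Since $K$ is algebraically closed, the valuative criterion lifts $\operatorname{Spec}R\to\operatorname{Spec}R_0$ to this alteration.

So the data descend to a regular local ring $R_1\to R$ in which $a$ and $b$ are units times monomials in regular parameters. Let $B$ be the local ring, below $w$, of the descended $R_1$-algebra. Give $B$ the log structure generated by the $y_i$, the $u_j$ and the parameters dividing $\pi$. It is a localization of a log smooth $R_1$-algebra, so it is log regular [Ka, Theorem 8.2]. Its locus of triviality is $\operatorname{Spec}B[1/\pi]$. Now apply (Q6).

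*Step 2.* Let $D'_j$ be the components of $\mathfrak T_k$. We claim that
$$0\to\mathbb Z^2\to\Gamma\oplus\bigoplus_i\mathbb Z_{D_i\times\mathfrak T_k}\oplus\bigoplus_j\mathbb Z_{\mathfrak Y_k\times D'_j}\to\overline{\mathcal M}\to0$$
is exact, where $\mathbb Z^2$ records the two defining equations.

Surjectivity is Step 1. Suppose that $c\,y^\alpha u^\beta$ is a unit at $w$, where only coordinates vanishing at $w$ occur. For each component $D_i\times D'_j$ through $w$, evaluate at a $K$-point reducing to a general point of that component. This gives $|c||a|^{\alpha_i}|b|^{\beta_j}=1$. Hence the $\alpha_i$ are all equal, as are the $\beta_j$, which proves exactness.

Each of $\mathfrak W_k$, $D_i\times\mathfrak T_k$ and $\mathfrak Y_k\times D'_j$ is a finite union of closed subsets whose intersections are all non-empty and irreducible. Constant sheaves on irreducible spaces are flasque, and the nerve of each of these closed coverings is a simplex. So constant sheaves on these spaces have no higher cohomology. It follows that
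$$H^1(\overline{\mathcal M})=0,\qquad H^0(\overline{\mathcal M})=\Gamma\oplus\mathbb Z^m\oplus\mathbb Z^s.$$

By Step 1, a line bundle on $W$ gives a class in $H^1(\mathcal M)$. This class lifts to $H^1(\mathcal O_{\mathfrak W}^\times)$. Two extensions differ by a section of $\overline{\mathcal M}$. ∎

**Lemma 3.2.** Let $\mathfrak Y$ be small, and let $(C,o)$ be $(\mathbb A^1_k,0)$ or $(\mathbb G_{m,k},1)$. For any line bundle on $\mathfrak Y_k\times C$, a generator on $\mathfrak Y_k\times o$ extends to a global generator.

*Proof.* Each $D_i$ is smooth, so the generator extends to a generator $e_i$ on $D_i\times C$. On $D_{\{i,j\}}\times C$ we have $e_i/e_j=1$ if $C=\mathbb A^1$, and $e_i/e_j=z^{n_{ij}}$ if $C=\mathbb G_m$. The integers $n_{ij}$ form a cocycle on a simplex. So we can multiply the $e_i$ by powers of $z$ to make them agree. Sections on the components of a strict normal crossings scheme that agree on the intersections glue. ∎

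## 4. Good metrics and norms

By (Q3), fix an étale covering $Y=\coprod Y_i\to X$ by the generic fibres of finitely many affine small $\mathfrak Y_i$. Let $\mathfrak T$ be small. Call a metric on a line bundle on $X\times T$ *good* if its pullback to each $Y_i\times T$ is formal on $\mathfrak Y_i\times\mathfrak T$.

Let $\Lambda$ be the group of locally constant Čech cocycles $\beta:Y\times_XY\to\mathbb Z$. It is free of finite rank. The descent datum $z^\beta$ on the trivial bundle over $Y\times\mathbb G_m$ defines a homomorphism $\tau_\beta:\mathbb G_m\to P$. Together these give a homomorphism
$$\tau:\mathbb T=\Lambda\otimes\mathbb G_m\to P.$$

**Proposition 4.1.** Let $\mathfrak T$ be small, and let $L$ be a line bundle on $X\times T$ trivialized on $X\times t_0$, where $t_0\in T(K)$. There is a morphism $h:T\to\mathbb T$ with $h(t_0)=1$ such that $L-\tau(h)$ has a good metric that is trivial on $X\times t_0$. If $\mathfrak T$ is smooth, one can take $h=1$.

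*Proof.* By Lemma 3.1, choose a formal metric $\|\cdot\|_i$ on $L|_{Y_i\times T}$. Its restriction to $Y_i\times t_0$ differs from the trivial metric by some $\gamma|y^\alpha|$. Dividing by this function, we make the restriction trivial.

Put $v_j=u_j/u_j(t_0)$ for $1\le j\le s$. Let $w\in(Y_i\times_XY_{i'})(K)$ lie over $x\in X(K)$. Then $\|\cdot\|_i$ and $\|\cdot\|_{i'}$ induce two formal metrics on $L|_{x\times T}$ that agree at $t_0$. By Lemma 3.1, their ratio is
$$\delta(w,t)=\prod_j|v_j(t)|^{\beta_j(w)}$$
for unique integers $\beta_j(w)$. Each $\beta_j$ satisfies the cocycle condition.

We show that $\beta_j$ is locally constant. Fix $t\in T(K)$. On each member of a finite covering by connected affinoids, $\delta(\cdot,t)$ is the absolute value of a unit. Its set of values there is an interval in the divisible group $\Gamma$. These values also lie in the finitely generated group spanned by the $|v_j(t)|$, so the interval is a point. Thus $\delta(\cdot,t)$ is constant on connected components for every $t$. By uniqueness, so are the $\beta_j$.

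Hence $\beta_j\in\Lambda$. Put $h=\prod_j\beta_j(v_j)^{\pm1}$, with the sign that cancels $\delta$. Give the standard generator of $\tau(h)$ on $Y\times T$ norm $1$. The resulting metrics on the pullbacks of $L-\tau(h)$ agree over $Y\times_XY$, so they descend. If $\mathfrak T$ is smooth, then $s=0$ and $h=1$. ∎

A good metric on $L$ gives, by reduction, line bundles $\bar L_i$ on $\mathfrak Y_{i,k}\times\mathfrak T_k$. For $x\in X(K)$, the formal metric on $L|_{x\times T}$ gives a line bundle $\bar L_x$ on $\mathfrak T_k$. If $y\in Y_i(K)$ lies over $x$, then $\bar L_x=\bar L_i|_{\bar y\times\mathfrak T_k}$.

**Proposition 4.2.** There are a distinguished model $\mathfrak X$ of $X$ and an integer $N\ge1$ such that the following holds for every small $\mathfrak T$ and every $L$ on $X\times T$ with a good metric.

(a) The metric on $L^{\otimes N}$ is formal on $\mathfrak X\times\mathfrak T$. Let $\mathcal N$ be the corresponding extension.

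(b) Let $C\subset\mathfrak T_k$ be a reduced closed subscheme. Suppose that the $\bar L_i$ have generators $e_i$ on $\mathfrak Y_{i,k}\times C$. Suppose also that, for $y\in Y_i(K)$ over $x$, the generator $e_x=e_i|_{\bar y\times C}$ of $\bar L_x|_C$ depends only on $x$. Then $\mathcal N$ is trivial on $\mathfrak X_k\times C$.

*Proof. Construction of the model.* By [dJvdP, Proposition 3.1.4], $X$ has a finite covering by connected affinoids $U_a$ such that $Y|_{U_a}$ is open in a finite étale $U_a$-space $V_a$. Let $Z_a\to U_a$ be the finite étale cover parametrizing orderings of the fibres of $V_a$, and let $d_a$ be its degree. Pull back the $Y_i|_{U_a}$ along the projections $Z_a\to V_a$. Since $Y\to X$ is surjective, this gives a finite covering of $Z_a$ by affinoid opens $Z_{ab}$, each with an $X$-morphism to some $Y_i$.

Choose a model $\mathfrak X$ in which each $U_a$ comes from an open $\mathfrak U_a$. Choose models of the $Z_a$, proper over $\mathfrak U_a$, in which the $Z_{ab}$ come from opens. By (Q2), after blowing up $\mathfrak X$, these models are flat over $\mathfrak U_a$. They are then quasi-finite, hence finite.

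Replace $\mathfrak X$ by its normalization, and let $\mathfrak Z_a$ be the normalization of $\mathfrak U_a$ in $Z_a$. It is finite over $\mathfrak U_a$ and is covered by opens $\mathfrak Z_{ab}$ with generic fibres $Z_{ab}$. By (Q1), each map $Z_{ab}\to Y_i$ extends to $\mathfrak Z_{ab}\to\mathfrak Y_i$. Let $N$ be a common multiple of the $d_a$.

(a) The pullback of the metric is formal on $\mathfrak Z_a\times\mathfrak T$, which is finite over $\mathfrak U_a\times\mathfrak T$. So, locally on $\mathfrak U_a\times\mathfrak T$, the pullback of $L$ has a generator $\sigma$ of norm $1$. The norm of $\sigma$ along the finite étale generic fibre is the generator of $L^{\otimes d_a}$ given by
$$\operatorname{Nm}(\sigma)(x,t)=\bigotimes_{z\mapsto x}\sigma(z,t).$$
Hence $\operatorname{Nm}(\sigma)^{N/d_a}$ is a generator of $L^{\otimes N}$ of norm $1$.

(b) The pullbacks of the $e_i$ to the $\mathfrak Z_{ab,k}\times C$ agree at all $k$-points of the overlaps. These schemes are reduced, so the pullbacks glue to a generator $e$ on $\mathfrak Z_{a,k}\times C$.

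By finiteness, near any point of $\mathfrak U_{a,k}\times C$ we can choose $\sigma$ in (a) to lift $e$. The reduction of $\operatorname{Nm}(\sigma)^{N/d_a}$ at $(\bar x,c)$ is then $e_x(c)^{\otimes N}$. This value is independent of $a$ and $\sigma$. Since $\mathfrak X_k\times C$ is reduced, these local generators glue. ∎

## 5. Three tools

### The formal Picard scheme

Let $\mathfrak X$ be any distinguished model of $X$. It is proper and flat, it has a section, and its special fibre is reduced and connected. By Artin's theorem, its Picard functor over $R/\pi^n$ is an algebraic space locally of finite presentation [St, Tag 0D2C]. This space is a thickening of the Picard scheme of $\mathfrak X_k$, so it is a scheme.

The identity components for varying $n$ form a separated formal group $\mathfrak P(\mathfrak X)$, topologically of finite type and possibly not flat. Its universal bundle gives a homomorphism $\iota:\mathfrak P(\mathfrak X)_\eta\to P$.

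**Lemma 5.1.** The map $\iota$ is a monomorphism. For every finite local $K$-algebra $A$, it is bijective on the $A$-points that reduce to the origin.

*Proof.* Let $\mathfrak n$ be the maximal ideal of $A$. It is the filtered union of its finitely generated $R$-submodules $\mathfrak n_0$ that are closed under multiplication. The $A$-points of $\mathfrak P(\mathfrak X)_\eta$ at the origin form the group
$$\varinjlim H^1(\mathfrak X,1+\mathcal O_{\mathfrak X}\otimes_R\mathfrak n_0)=H^1(\mathfrak X,1+\mathcal O_{\mathfrak X}\otimes_R\mathfrak n).$$
A deformation of the trivial bundle is trivial on affinoids, so this group is $\ker(P(A)\to P(K))$.

Next let $\mathcal L\in\mathfrak P(\mathfrak X)(R)$ be trivial on $X$. Scale a generator on $X$ to have supremum norm $1$. It becomes a section of $\mathcal L$ with non-zero reduction.

The bundle $\mathcal L_k$ is numerically trivial. So on each irreducible component of $\mathfrak X_k$ this section vanishes identically or nowhere, since otherwise $\mathcal L_k$ would have positive degree on some curve. By connectedness it vanishes nowhere, and $\mathcal L$ is trivial.

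By (Q4), $\ker\iota$ is a closed subgroup. It has one point and zero tangent space, so it is trivial. ∎

From now on we regard $\mathfrak P(\mathfrak X)_\eta$ as a subfunctor of $P$.

### Roots

**Lemma 5.2.** Let $G$ be a smooth commutative rigid group, $u:G\to P$ a homomorphism, and $N\ge1$. There are a smooth commutative rigid group $H$, a finite homomorphism $f:H\to G$ and a homomorphism $v:H\to P$ such that $Nv=uf$ and
$$v(H(K))=\{L\in P(K):NL\in u(G(K))\}.$$

*Proof.* By induction we may assume that $N=\ell$ is prime.

*Case $\ell\ne\operatorname{char}K$.* Let $T$ be smooth and $L\in P(T)$. By the Kummer sequence, the obstruction to étale-local $\ell$-th roots of $L$ is a section of $R^2\mathrm{pr}_{T*}\mu_\ell$. By (Q5), it vanishes on an open and closed part of $T$. There the roots form a torsor under the finite locally constant sheaf $R^1\mathrm{pr}_{T*}\mu_\ell$.

So the sheaf of roots on $T_{\text{ét}}$ is a finite étale $T$-space. By (Q5), its fibre at $t\in T(K)$ is the set of roots of $L_t$. Comparing fibres shows that this construction commutes with every morphism of smooth spaces. Applied to $u\in P(G)$, it represents $\{(L',g):\ell L'=u(g)\}$ on smooth spaces. This is the required group.

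*Case $\ell=p=\operatorname{char}K$.* Let $\varphi:X\to X^{(p)}$ be the relative Frobenius, and let $P_1$ be the functor $P$ for $X^{(p)}$. We claim that $\varphi^*:P_1\to P$ is representable by finite morphisms.

Let $L\in P(\operatorname{Sp}A)$. By Cartier descent [Kz, Theorem 5.1], its preimages under $\varphi^*$ correspond to relative connections on $L$ with zero curvature and zero $p$-curvature. The proof of Cartier descent is a computation in étale coordinates, so it applies here and after any base change on $A$.

A connection exists exactly where the Atiyah class in $H^1(X,\Omega^1)\otimes_KA$ vanishes. Once one connection is chosen, zero curvature is an affine-linear condition on $H^0(X,\Omega^1)\otimes_KA$, whose linear part $d$ is defined over $K$. So, after passing to a quotient of $A$, the flat connections are universally of the form
$$\nabla=\nabla_0+\sum a_i\omega_i,$$
where the $\omega_i$ are a basis of the closed global $1$-forms on $X$.

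By Jacobson's formula, the $p$-curvature of $\nabla$ on a local vector field $D$ of $X$ is
$$\psi_{\nabla_0}(D)+\sum a_i^p\,\omega_i(D)^p+\sum a_i\bigl(D^{p-1}(\omega_i(D))-\omega_i(D^p)\bigr).$$
Its vanishing is an equation in $H^0(X,\varphi^*\Omega^1_{X^{(p)}})\otimes_KA$. Since $K$ is perfect, the sections $D\mapsto\omega_i(D)^p$ are linearly independent over $K$. The equation therefore expresses each $a_i^p$ as an affine-linear function of the $a_j$. So it defines a finite $A$-algebra, which proves the claim.

Thus $H_1=(G\times_PP_1)_{\mathrm{red}}$ is a smooth group, finite over $G$, with a homomorphism $v_1:H_1\to P_1$. Frobenius twisting is invertible because $K$ is perfect, so we can write $(H_1,v_1)=(H^{(p)},v^{(p)})$. Let $f$ be the relative Frobenius $H\to H_1$ followed by $H_1\to G$.

The pullback of $v^{(p)}$ under the relative Frobenius of $X\times H$ is $pv$. Hence $pv=uf$. Conversely, if $pL=u(g)$, then $(g,L^{(p)})\in H_1(K)$, so $L\in v(H(K))$. ∎

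### Pépin's extension theorem for formal schemes

The next lemma is the formal analogue of [Pé, Théorème 2.1]. We finish its proof with the standard determinant construction.

**Lemma 5.3.** Let $\mathfrak T$ be smooth and quasi-compact, and let $L$ be a line bundle on $X\times T$. There is a distinguished model $\mathfrak X'$ of $X$ such that $L$ extends to a line bundle on $\mathfrak X'\times\mathfrak T$.

*Proof.* Choose a model $\mathfrak X'$ and a coherent extension $\mathcal F$ of $L$ to $\mathfrak X'\times\mathfrak T$. Apply (Q2) to the projection to $\mathfrak X'$. After blowing up $\mathfrak X'$, the sheaf $\mathcal F$ is flat over $\mathfrak X'$.

The fibres of the projection are regular, of dimension at most $d$, say. Modulo each $\pi^n$, a $d$-th syzygy of $\mathcal F$ is flat over the base and locally free on the fibres. It is therefore locally free. So $\mathcal F$ is perfect, and its determinant [KM] is a line bundle extending $L$. Finally, pull back to the normalization of $\mathfrak X'$. ∎

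## 6. The formal part of the Picard variety

Fix $\mathfrak X$ and $N$ as in Proposition 4.2, and put
$$\mathfrak P=\mathfrak P(\mathfrak X),\qquad \Pi=\{L\in P(K):NL\in\mathfrak P_\eta(K)\}.$$
Lemma 5.2 gives a finite homomorphism $H\to(\mathfrak P_\eta)_{\mathrm{red}}$ and a homomorphism $v:H\to P$ with $v(H(K))=\Pi$. By (Q1), the normalization $\mathfrak H$ of $\mathfrak P$ in $H$ is a smooth formal group, finite over $\mathfrak P$. Its identity component $\mathfrak H^0$ is our parameter space.

By Lemma 5.3, the family $v$ extends to $\mathfrak X'\times\mathfrak H^0$ for some distinguished model $\mathfrak X'$. Twisting by the inverse of its fibre at the origin gives a pointed morphism $\mathfrak H^0\to\mathfrak P'=\mathfrak P(\mathfrak X')$.

Let $\mathfrak G$ be the identity component of the normalization of $\mathfrak P'$ in $(\mathfrak P'_\eta)_{\mathrm{red}}$. It is a smooth connected formal group. By Lemma 5.1, its generic fibre $G$ is a subfunctor of $P$. By (Q1), the pointed morphism lifts to a homomorphism $\lambda:\mathfrak H^0\to\mathfrak G$ with generic fibre $v$.

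Now apply Propositions 4.1 and 4.2(a) to the universal bundle on $X\times G$. It has a good metric that is trivial at the origin. The extension of its $N$-th power gives a homomorphism $\nu:\mathfrak G\to\mathfrak P$, whose generic fibre is multiplication by $N$ in $P$.

**Proposition 6.1.**

(a) $G(K)$ is a subgroup of finite index in $\Pi$, and $\nu_k$ is finite.

(b) Let $\mathfrak T$ be small. Suppose that $L$ on $X\times T$ has a good metric and is trivial, as a metrized bundle, on some $X\times t_0$. Then the class of $L$ is induced by a unique morphism $\mathfrak T\to\mathfrak G$.

*Proof.* (a) We have $v(H^0(K))\subset G(K)\subset\Pi=v(H(K))$, and $H^0(K)$ has finite index in $H(K)$. This proves the first assertion.

It also shows that the image of $\lambda_k$ has finite index in the connected group $\mathfrak G_k$. So $\lambda_k$ is surjective. The composite $\nu\lambda$ is the finite map $\mathfrak H^0\to\mathfrak P$, as one checks on generic fibres. Hence $\nu_k$ has finite kernel and is finite.

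(b) By Proposition 4.2(a), $NL$ comes from a morphism $\mathfrak T\to\mathfrak P$. In particular $L_t\in\Pi$ for all $t\in T(K)$.

Let $G^+$ be the identity component of $\mathfrak P'_\eta$, so that $G=G^+_{\mathrm{red}}$. Let $V\to P$ be the disjoint union of the translates of $G^+$ by representatives of the finite group $\Pi/G(K)$. By (Q4), $\Sigma=T\times_PV$ is a closed subspace of $T\times V$. It is therefore quasi-compact.

By Lemma 5.1, $\Sigma\to T$ is bijective on points with values in every finite local $K$-algebra. So it is bijective and induces isomorphisms of completed local rings. It thus maps each affinoid open of $\Sigma$ lying over an affinoid of $T$ isomorphically onto an affinoid subdomain [BGR, §§7.3.3 and 8.2.1]. Finitely many of these cover $T$, so $\Sigma\cong T$.

Since $T$ is reduced and connected and $L_{t_0}=0$, the resulting map $T\to V$ lands in $G$. By (a), $\nu$ is affine. So (Q1) extends $T\to G$ uniquely to $\mathfrak T\to\mathfrak G$. ∎

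Together with Proposition 4.1, this is a Néron mapping property. Every family over a smooth connected formal scheme that is trivial at one point comes from $\mathfrak G$. All such families therefore extend over the single model $\mathfrak X'$.

**Proposition 6.2.** The group $\mathfrak G_k$ is semi-abelian.

*Proof.* Otherwise it contains a closed subgroup $C\cong\mathbb G_a$. Let $L$ be the universal bundle with its good metric. By Lemma 3.2, the trivialization at the origin extends to generators $e_i$ of $\bar L_i$ on $\mathfrak Y_{i,k}\times C$.

Two generators of $\bar L_x|_C$ that agree at the origin are equal, because units on $\mathbb A^1$ are constant. So Proposition 4.2(b) applies and gives $\nu_k(C)=0$. This contradicts Proposition 6.1(a). ∎

Homomorphisms from tori to smooth commutative groups lift uniquely across nilpotent thickenings [SGA3, IX, §3]. So the maximal torus of $\mathfrak G_k$ lifts, and we obtain an exact sequence
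$$0\to\mathfrak S\to\mathfrak G\to\mathfrak A\to0.$$
Here $\mathfrak A$ is a formal abelian scheme and $\mathfrak S\cong\hat{\mathbb G}_m^r$, where $\hat{\mathbb G}_m=\operatorname{Spf}R\langle z^{\pm1}\rangle$.

Let $\beta\in\Lambda$. On $\{|z|=1\}$, the transition functions of $\tau_\beta$ have absolute value $1$. So $\tau_\beta$ has a good metric there, trivial at $z=1$. By Proposition 6.1(b), it defines a homomorphism $\hat{\mathbb G}_m\to\mathfrak G$. We obtain
$$\theta:\Lambda\to\operatorname{Hom}(\hat{\mathbb G}_m,\mathfrak G)=X_*(\mathfrak S).$$

**Proposition 6.3.** The map $\theta$ is surjective.

*Proof.* Let $\chi:\hat{\mathbb G}_m\to\mathfrak G$ be a homomorphism. Let $L$ be the pullback of the universal bundle with its good metric. By Lemma 3.2, choose generators $e_i$ of $\bar L_i$ on $\mathfrak Y_{i,k}\times\mathbb G_m$ that extend the trivialization at $1$.

Let $W$ be a connected component of $Y_i\times_XY_j$, and put $\mathfrak W=\operatorname{Spf}\mathcal O(W)^\circ$. The two extensions of $L$ pulled back to $\mathfrak W\times\hat{\mathbb G}_m$ define the same metric, so they coincide. Thus $e_i/e_j$ is a unit on $\mathfrak W_k\times\mathbb G_m$, equal to $1$ at $z=1$. Since $\mathfrak W_k$ is reduced and connected, this unit is a power of $z$.

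The exponents form a cocycle. With the appropriate sign, we get $\beta\in\Lambda$ such that $L-\tau_\beta$ satisfies the hypothesis of Proposition 4.2(b) with $C=\mathbb G_m$. Hence $\nu_k\circ(\chi-\theta(\beta))_k=0$.

Since $\nu_k$ is finite, $(\chi-\theta(\beta))_k=0$. By uniqueness of lifts, $\chi=\theta(\beta)$. ∎

## 7. Proof of Theorem A for algebraically closed $K$

### The group $E/M$

Put $S=X_*(\mathfrak S)\otimes\mathbb G_m$. By Proposition 6.3, $\theta$ induces a split surjection $\mathbb T\to S$ whose kernel is a torus. The map $\tau$ vanishes on the unit torus of this kernel, which is a non-empty open subspace. By (Q4) and the identity theorem, it vanishes on the whole kernel. So $\tau$ factors through a homomorphism $\tau_S:S\to P$, which agrees on $\mathfrak S_\eta$ with the inclusion $G\subset P$.

Form the Raynaud extension $E=(S\times G)/\mathfrak S_\eta$ (see [BL1] or [Lü, Chapter 6]). It is an extension of $\mathfrak A_\eta$ by $S$, and it contains $G$ as an open subgroup. It has a valuation map $\operatorname{val}:E(K)\to\mathbb R^r$ with kernel $G(K)$. The preimage of a bounded set lies in a quasi-compact open subspace.

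The maps $\tau_S$ and $G\subset P$ define a homomorphism $q:E\to P$. By (Q4), its kernel $M$ is a closed subgroup. Since $G\to P$ is a monomorphism, $M\cap G$ is the reduced origin. By translation, $M$ is reduced and zero-dimensional. It therefore meets every quasi-compact open in a finite set.

Thus $\operatorname{val}$ maps $M$ isomorphically onto a discrete subgroup of $\mathbb R^r$. In other words, $M$ is a lattice of some rank $\rho\le r$. The quotient $Q=E/M$ is a smooth separated connected group, and $q$ induces a monomorphism $Q\to P$.

Choose a coordinate subtorus $S'\subset S$ of rank $r-\rho$ whose valuations span a complement to the span of $\operatorname{val}(M)$. Then $M$ is a lattice of full rank in $E/S'$, so $(E/S')/M$ is abeloid. The group $Q$ is an extension of this abeloid variety by $S'$.

### Representability

Let $\mathfrak T$ be small, $L\in P(T)$ and $t_0\in T(K)$. By Propositions 4.1 and 6.1(b),
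$$L-L_{t_0}\in\tau(\mathbb T(T))+G(T)\subset Q(T).\tag{1}$$

Now let $T$ be any connected smooth space and $L\in P(T)$. By (Q3), $T$ has an étale covering by generic fibres $T_j$ of small formal schemes. By (1), the class of $L_t$ in $P(K)/Q(K)$ is constant on the image of each $T_j$. These images form an admissible open covering, so the class is constant on $T$.

Let $L_0\in P(K)$ represent this class. By (1), $L-L_0$ lies in $Q(T_j)$ for each $j$. Since $Q$ is an étale subsheaf of $P$, it lies in $Q(T)$. Hence $\operatorname{Pic}_X$ is represented by a disjoint union of copies of $Q$ indexed by $P(K)/Q(K)$. This proves parts 1 and 2.

### The Néron–Severi group

By (Q3), choose an étale covering of $Y\times_XY$ by the generic fibres of finitely many affine small $\mathfrak V_l$.

Consider the group of line bundles on $X$ equipped with a formal metric over each $\mathfrak Y_i$, with no compatibility required. By Lemma 3.1, it surjects onto $P(K)$. On $V_l$, the ratio of the two pulled-back metrics is a constant times the absolute value of a monomial. The exponents define a homomorphism to a finitely generated group. It suffices to show that its kernel has finitely generated image in $P(K)/Q(K)$.

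For an element of the kernel, the ratio is a locally constant $\Gamma$-valued cocycle on $Y\times_XY$. Since $\Gamma$ is torsion-free, this cocycle lies in $\Lambda\otimes\Gamma$. After twisting by an element of $\tau(\mathbb T(K))\subset Q(K)$, the bundle therefore has a good metric.

By Proposition 4.2(a), the rule $L\mapsto\mathcal N_k$ maps the group of bundles on $X$ with a good metric to the Néron–Severi group of $\mathfrak X_k$. That group is finitely generated [SGA6, XIII, 5.1]. The bundles in the kernel of this map lie in $\Pi$, and $\Pi/G(K)$ is finite. This proves part 3. ∎

## 8. Arbitrary ground fields

Now let $K$ be arbitrary, and apply §§2–7 to $X_{\mathbb C_K}$. We descend the result. Below, $K'$ is a finite Galois extension of $K$ with $X(K')\ne\emptyset$, which we enlarge finitely many times. Its valuation ring is $R'$. Recall that $K^{\mathrm{sep}}$ is dense in $\mathbb C_K$.

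**The group $\mathfrak G$ descends.** In §6 we may replace $\mathfrak X'$ by any distinguished model dominating it. Fix a model of $X$ over $K$. Some admissible blow-up of its base change dominates $\mathfrak X'$. The ideal of this blow-up is open and finitely generated, so it is defined over some $R'$. By the reduced fibre theorem [BLR], the normalization has geometrically reduced special fibre after a further finite separable extension. So we may assume that $\mathfrak X'$, $\mathfrak P'$ and $G^+$ are defined over $K'$.

Consider the torsion points of $G$ whose order is invertible in the residue field. They are defined over $K^{\mathrm{sep}}$, since the corresponding torsion subgroups of $G^+$ are unramified. Their reductions are dense in the semi-abelian special fibre of $\mathfrak G$. So they are Zariski dense in the generic fibre of every affine open of $\mathfrak G$.

Thus $G^+_{\mathrm{red}}$, formed over $K'$, is covered by affinoids on which evaluation at separable points is injective. This injectivity persists after completed tensor product with $\mathbb C_K$: expand a given element in a Schauder basis of a closed $K'$-subspace of $\mathbb C_K$ of countable type. Hence $G^+_{\mathrm{red}}$ stays reduced over $\mathbb C_K$, and so it descends $G$.

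By the reduced fibre theorem again, $\mathfrak G$ descends. Its torus splits after an unramified extension, so $E$ descends.

**The map $Q\to P$ descends.** The map $\tau_S$ is given by finitely many integral cocycles on a quasi-compact étale covering of $X_{\mathbb C_K}$. These descend to a finite separable extension [dJvdP, §3.7]. By (Q4), the agreement of $\tau_S$ with $G\to P$ on $\mathfrak S_\eta$ can be checked over $\mathbb C_K$. So $q$ descends.

Its kernel is étale, with a finitely generated group of geometric points, so it becomes constant after enlarging $K'$. We obtain $Q'=E/M\to P$ over $K'$.

Let $T$ be a smooth affinoid over $K'$, and let $L\in P(T)$ lie in $Q$ after base change to $\mathbb C_K$. By (Q4), $T\times_PQ'$ is a rigid space. Its projection to $T$ is an isomorphism over $\mathbb C_K$, hence an isomorphism. So $L\in Q'(T)$.

**Representability.** Let $\Delta$ be the subgroup of the geometric Néron–Severi group formed by the classes of bundles defined over finite separable extensions of $K'$. It is finitely generated by §7. So we may assume that all its elements are represented over $K'$.

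Every non-empty smooth space has a point over a finite separable extension. So a family over a connected smooth $K'$-space has class in $\Delta$ on one geometric component. By Galois conjugation, it has the same class on all of them. By the preceding paragraph, $\coprod_\Delta Q'$ represents $\operatorname{Pic}_{X_{K'}}$.

The Galois descent datum on this separated space is a finite étale equivalence relation with closed diagonal. Such a relation has a separated analytic quotient [CT, Theorem 1.2.2]. The quotient represents $\operatorname{Pic}_X$, and its identity component becomes $Q$ over $\mathbb C_K$. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** We may assume that $K=\mathbb C_K$. By Kummer theory and Theorem A(3), $H^1_{\text{ét}}(X,\mathbb Z_\ell(1))=T_\ell Q$. Since $E(K)$ is divisible, there is an exact sequence
$$0\to T_\ell E\to T_\ell Q\to M\otimes\mathbb Z_\ell\to0.$$
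The module $T_\ell E$ has rank $2g+r$. This proves part 1.

In characteristic zero, the group $G^+$ is smooth. By Lemma 5.1, its tangent space is $H^1(X,\mathcal O_X)$. Hence $h^{0,1}=\dim G=g+r$. Degeneration of the Hodge–Tate spectral sequence [BMS, Theorem 13.3] gives $h^{0,1}+h^{1,0}=2g+r+\rho$, so $h^{1,0}=g+\rho$. Finally, $Q$ is proper if and only if $\rho=r$. ∎
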